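\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Log}{\mathrm{Log}}
\DeclareMathOperator{\rk}{rk}
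\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}

\title[Determinants of cohomology]{Determinants of cohomology for complex algebraic varieties: motivated cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The top exterior power of the middle cohomology of a smooth projective complex variety \(X\) is spanned by a Hodge class on a power of \(X\). We prove that this class is motivated in the sense of Andr\'e, for every \(X\). The same holds for the Weil classes attached to an automorphism of finite order of any surface. Both results come from a formula for an arbitrary Nori motivic sheaf: up to a motive of Fermat type, the determinant of its cohomology is the Euler integral of the determinants of its stalks. We do not prove that the classes are algebraic. Our results reduce that question to the Lefschetz standard conjecture.
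\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations}
Let \(X\) be a smooth connected projective complex variety of dimension \(n\), and put \(b=\dim\HH^{n}(X,\Q)\). The line
\begin{equation}\label{eq:det}
\textstyle\bigwedge^{b}\HH^{n}(X,\Q)\subset \HH^{n}(X,\Q)^{\otimes b}\subset\HH^{nb}(X^{b},\Q)
\end{equation}
is a Hodge structure of rank one, so it consists of Hodge classes. We call a generator the \emph{determinant class} of \(X\). Like the K\"unneth components of the diagonal, it comes from linear algebra alone and gives a test of the Hodge conjecture on every variety (cf.~\cite{Voi}). Its algebraicity is open already for surfaces. The case of K3 surfaces is contained in the recent preprint \cite{OAI}.

Andr\'e \cite{And} introduced the \emph{motivated} classes, which are obtained from algebraic classes by inverting Lefschetz operators. They are absolute Hodge, and they are algebraic if the Lefschetz standard conjecture holds. He proved that they are stable under flat deformation and that every Hodge class on an abelian variety is motivated. These two theorems show that the determinant class is motivated when \(X\) deforms to a variety with abelian motive, as a hypersurface does. They do not reach a general \(X\), which may be rigid. For even \(n\), the Tate twist of \eqref{eq:det} defines a character of order at most two of the motivic Galois group, and this group is not known to be connected.

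Much more is known about the realizations of determinants. Deligne conjectured that motives of rank one come from algebraic Hecke characters \cite[\S8]{DelL}. The \(\ell\)-adic determinant of cohomology was computed by Laumon \cite{Lau} and Saito \cite{Sai}. Its periods were computed by Loeser--Sabbah \cite{LS}, Terasoma \cite{Tera} and Saito--Terasoma \cite{ST}, and Fres\'an \cite{Fre} deduced an alternating form of the Gross--Deligne conjecture for automorphisms of finite order. These results do not produce motivated correspondences. For curves with an automorphism, Schoen \cite{Sch} constructed algebraic cycles representing determinant classes of Weil type.

The purpose of this paper is to prove the determinant formula between the motives themselves, over \(\mathbb{C}\) and up to a factor of Fermat type.

\subsection{Statements of the main results}
Our first result has no hypothesis on the variety.

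\begin{theorema}[=Theorem \ref{thm:det}]
The determinant class of every smooth connected projective complex variety is motivated.
\end{theorema}

Let \(\mathsf{A}\) be the group of Nori motives of rank one with coefficients in \(\Qb\), modulo those in the Tannakian category generated by Fermat curves. For a bounded complex \(M\) of Nori motives, let \(\delta(M)\in\mathsf{A}\) be the class of its determinant.

\begin{theorema}[=Theorem \ref{thm:main}]
Let \(F\) be a bounded complex of Nori motivic sheaves on a quasi-projective complex variety \(X\). Then
\[
\delta\bigl(\RG_{c}(X,F)\bigr)=\int_{X}\delta(F_{x})\,d\chi .
\]
\end{theorema}

The proof has three steps. First, by moving a branch point along \(\PP^{1}\), we show that twisting by a character of a Kummer cover does not affect the formula. Next we treat constant coefficients, by showing that \(\delta\) is additive on smooth divisors. This step adapts the reduction to hypersurfaces of Levine--Morel \cite{LM} and the double point degenerations of Levine--Pandharipande \cite{LP}. Together, the two steps cover all coefficients with finite monodromy. Finally we reduce the general case to this one by taking a top exterior power for multiplicative convolution. The use of symmetric powers of a curve for such a purpose goes back to Deligne (cf.~\cite{Tera}), and the convolution formalism is that of Katz \cite{Kat} and Gabber--Loeser \cite{GL}.

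Now let \(g\) be an automorphism of \(X\) of finite order, and let \(V\subset\HH^{n}(X,\Q)\) be the kernel of the \(m\)th cyclotomic polynomial evaluated at \(g^{\ast}\). Put \(K=\Q(\zeta_{m})\) and \(r=\dim_{K}V\). The Hodge classes in \(\bigwedge_{K}^{r}V\subset\HH^{nr}(X^{r},\Q)\) are the \emph{Weil classes} of \(g\).

\begin{theorema}[=Theorem \ref{thm:weil}]
Suppose that, for \(k\ne n\), the eigenspaces of \(g^{\ast}\) on \(\HH^{k}(X)\) for the primitive \(m\)th roots of unity are motives of abelian type. Then the Weil classes of \(g\) are motivated. The hypothesis holds for every surface.
\end{theorema}

\begin{remark}
These theorems fall short of the Hodge conjecture for the classes in question. The proofs invert morphisms of motives that are bijective on cohomology, and we do not know that the inverses are algebraic. We also do not treat \(\det\HH^{k}(X)\) for even \(k\neq n\); see Remark \ref{rmk:limits}.
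\end{remark}

\section{Preliminaries}
We use the following conventions.
\begin{itemize}
\item Varieties are reduced and quasi-projective over \(\mathbb{C}\).
\item Coefficients are in \(\Qb\). That is, we take objects with rational coefficients and an action of a number field, which is enlarged when needed.
\item For a constructible function \(\varphi\) on \(X\) with values in an abelian group, \(\int_{X}\varphi\,d\chi=\sum_{a}\chi_{c}(\varphi^{-1}(a))\,a\).
\item Extension by zero is denoted by \(F\mapsto F_{!}\), and ``snc'' means simple normal crossing.
\end{itemize}

\subsection{Nori motivic sheaves}
Let \(\cD(X)\) be the bounded derived category of perverse Nori motives on \(X\), with unit object \(\one\). We rely on the following known results.
\begin{itemize}
\item[(N1)] The categories \(\cD(X)\) have the six operations, which extend to ind-objects. The Betti realization commutes with these operations, and it is exact and faithful on the perverse hearts. The category \(\cD(\mathrm{pt})\) is the bounded derived category of the Tannakian category of Nori motives \cite{IM,Tere,Tub}.
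\item[(N2)] The constituents of the realizations are of geometric origin. Hence their local monodromies are quasi-unipotent, and their determinants have finite monodromy \cite[Corollaire 4.2.8]{DelH}.
\item[(N3)] The category of pure Nori motives is equivalent to Andr\'e's category of motives, compatibly with the cohomology of smooth projective varieties; see \cite{Ara} and \cite[\S10.2]{HMS}.
\end{itemize}
By (N1), a morphism is invertible as soon as its realization is. We use this without further comment.

An object of \(\cD(X)\) is \emph{lisse} if its realization has locally constant cohomology sheaves. It is a \emph{motivic local system} if its realization is a local system in degree zero. On a smooth variety, a lisse object is an iterated extension of shifts of motivic local systems. Every object is lisse along the strata of some stratification.

A local system with finite monodromy has a canonical lift. If it is given by a finite \'etale Galois cover \(h\) with group \(G\) and a representation \(\rho\), the lift is \((h_{\ast}\one\otimes\rho)^{G}\). We call these objects \emph{Artin}; their stalks are sums of unit motives. A \emph{Kummer system} \(\cK\) is an Artin object of rank one on \(\Gm\). For an invertible function \(f\) we write \(\cK(f)=f^{\ast}\cK\).

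\subsection{The determinant and its defect}
A Nori motive is \emph{of Fermat type} if it lies in the Tannakian subcategory generated by the cohomology of the Fermat curves. This includes the Tate motives. We write the group \(\mathsf{A}\) of the introduction additively and set
\[
\delta(M)=\sum_{k}(-1)^{k}\,[\det\HH^{k}(M)]\in\mathsf{A},\qquad M\in\cD(\mathrm{pt}).
\]
This is additive in distinguished triangles. With \(\rk\) denoting the Euler characteristic,
\begin{equation}\label{eq:tensor}
\delta(M\otimes N)=\rk(N)\,\delta(M)+\rk(M)\,\delta(N).
\end{equation}

\begin{lemma}\label{lem:constant}
Let \(L\) be a motivic local system on a smooth connected variety \(Z\). Then \(\det L\simeq M\otimes\cA\), where \(M\) is a constant motive and \(\cA\) is Artin, both of rank one. In particular, \(\delta(L_{x})\) does not depend on \(x\).
\end{lemma}
\begin{proof}
By (N2), some Artin object \(\cA\) has the same realization as \(\det L\). Put \(M=\HH^{0}(Z,\cA^{\vee}\otimes\det L)\). The adjunction map \(M\otimes\cA\to\det L\) is invertible.
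\end{proof}

Thus \(x\mapsto\delta(F_{x})\) is a constructible function for every \(F\in\cD(X)\).

\begin{definition}
We say that \(F\) is \emph{null} if \(\delta(F_{x})=0\) for all \(x\). The \emph{defect} of \(F\) is
\[
\varepsilon(X,F)=\delta\bigl(\RG_{c}(X,F)\bigr)-\int_{X}\delta(F_{x})\,d\chi .
\]
\end{definition}

The defect is additive in triangles and over stratifications, and it vanishes when \(\dim X=0\). Since \(\chi_{c}(X,F)=\int\rk(F_{x})\,d\chi\), equation \eqref{eq:tensor} gives
\begin{equation}\label{eq:scalar}
\varepsilon(X,M\otimes F)=\rk(M)\,\varepsilon(X,F)
\end{equation}
for a constant motive \(M\).

\begin{lemma}\label{lem:devissage}
Let \(F\) be lisse on a smooth connected variety \(Z\). Suppose that each composition factor of each cohomology sheaf of its realization lifts to a motivic local system of defect zero. Then \(\varepsilon(Z,F)=0\).
\end{lemma}
\begin{proof}
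We may assume that \(F\) is a motivic local system, and we argue by induction on its rank. Choose a lift \(L\), of defect zero, of an irreducible subsystem of the realization. Put \(M=\HH^{0}(Z,L^{\vee}\otimes F)\). The evaluation map \(M\otimes L\to F\) realizes to the inclusion of a nonzero isotypic part of the socle. Its cone is a motivic local system of smaller rank satisfying the same hypothesis. Now apply \eqref{eq:scalar}.
\end{proof}

\begin{corollary}\label{cor:fermat}
Let \(F\) be lisse on \(Z=\PP^{1}\setminus\{0,1,\infty\}\), with all composition factors of rank one. Then \(\varepsilon(Z,F)=0\).
\end{corollary}
\begin{proof}
By (N2), each factor lifts to an Artin object \(\cA\). It is a summand of the direct image of \(\one\) from the Kummer cover \(\{x^{m}+y^{m}=1,\ xy\neq0\}\), for some \(m\). So the composition factors of \(\HH^{\bullet}_{c}(Z,\cA)\) are of Fermat type, and \(\varepsilon(Z,\cA)=0\).
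\end{proof}

\subsection{Nearby cycles}
We use the logarithmic description of nearby cycles, due to Beilinson \cite{Bei}; see \cite{Ayo,IM} for motivic versions. Let \(0\to\one\to\mathcal{U}\to\one(-1)\to0\) be the extension on \(\Gm\) whose stalk at \(t\neq1\) is \(\HH^{1}(\Gm,\{1,t\})\). Put
\[
\Log=\varinjlim_{k}\Sym^{k}\mathcal{U},\qquad \cL=\bigoplus_{\cK}\cK\otimes\Log,
\]
where \(\cK\) runs over all Kummer systems. Both are commutative algebras in ind-objects. There is an exact sequence
\begin{equation}\label{eq:log}
0\to\one\to\Log\to\Log(-1)\to0.
\end{equation}
The \(m\)th power map satisfies \([m]^{\ast}\mathcal{U}\simeq\mathcal{U}\). Hence
\begin{equation}\label{eq:L}
[m]^{\ast}\cL\simeq\cL^{\oplus m},\qquad \cK\otimes\cL\simeq\cL.
\end{equation}

Let \(\pi\colon W\to\Aff^{1}\) be a morphism, and let \(i\) and \(j\) be the inclusions of \(W_{0}=\pi^{-1}(0)\) and of its complement. Define
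\[
\Psi F=i^{\ast}j_{\ast}(j^{\ast}F\otimes\pi^{\ast}\cL).
\]
By quasi-unipotence, the realization of this bounded ind-object is essentially constant and equals the usual complex of nearby cycles. The perverse hearts have finite length and the realization is exact and faithful, so \(\Psi F\) belongs to \(\cD(W_{0})\).

The formula shows that \(\Psi\) commutes with proper direct images. It also gives maps
\[
i^{\ast}F\to\Psi F,\qquad h^{\ast}\Psi F\to\Psi h^{\ast}F,\qquad \Psi F\otimes\Psi F'\to\Psi(F\otimes F'),
\]
which realize to the usual ones. The last is compatible with the symmetry. We denote the cone of the first by \(\Phi F\). For the function \(\pi-c\) we write \(\Psi_{c}\) and \(\Phi_{c}\).

\begin{lemma}\label{lem:snc}
Let \(W\) be smooth and connected, and let \(D\supset W_{0}\) be a divisor that is snc near \(W_{0}\). Let \(L\) be lisse on \(W\setminus D\), and let \(x\in W\setminus D\) and \(y\in W_{0}\). If \(y\) lies on only one component of \(D\), along which \(\pi\) vanishes to order \(m\), then
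\[
\delta\bigl((\Psi L_{!})_{y}\bigr)=m\,\delta(L_{x}).
\]
Otherwise \(\delta((\Psi L_{!})_{y})=0\). In particular, \(\Psi L_{!}\) is null if \(L\) is null.
\end{lemma}
\begin{proof}
We may assume that \(L\) is a motivic local system. In analytic coordinates at \(y\), write \(\pi=z_{1}^{m_{1}}\cdots z_{r}^{m_{r}}\) with all \(m_{i}>0\), and \(D=\{z_{1}\cdots z_{s}=0\}\) with \(s\ge r\).

\smallskip\noindent\textbf{Case I. \(s>r\).}
Radial contraction in \(z_{s}\) retracts the Milnor fibre, compatibly with the stratification, onto a locus where \(L_{!}\) vanishes. So the stalk is zero.

\smallskip\noindent\textbf{Case II. \(s=r\ge2\).}
Shrink \(W\) so that \(D=W_{0}\) as sets and the first component has an algebraic equation \(u\). Consider
\[
Q=\bigl(j_{\ast}(L\otimes\pi^{\ast}\cL\otimes u^{\ast}\Log)\bigr)_{y}.
\]
The map \(\mathbb{Z}^{r}\to\mathbb{Z}^{2}\) induced by \((\pi,u)\) on local fundamental groups has finite cokernel. By Shapiro's lemma, the realization of \(Q\) is a summand of a finite sum of copies of the cohomology of the kernel with coefficients in \(L\). It is thus finite-dimensional, and \(Q\in\cD(\mathrm{pt})\). The sequence \eqref{eq:log} gives a triangle \((\Psi L_{!})_{y}\to Q\to Q(-1)\), and \(\delta(Q(-1))=\delta(Q)\).

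\smallskip\noindent\textbf{Case III. \(s=r=1\).}
The stalk does not change when we restrict to a curve through \(y\) transverse to \(D\), or pass to an \'etale neighborhood of \(y\). We may therefore assume that \(W\) is a curve and \(\pi=z^{m}\) for a local parameter \(z\). By \eqref{eq:L} it suffices to treat \(m=1\). Then \(\Psi\) is a symmetric monoidal functor on motivic local systems. With the notation of Lemma \ref{lem:constant}, \(\det\Psi L\simeq M\otimes\Psi\cA\). On an \'etale neighborhood of \(y\) we have \(\cA\simeq\cK(z)\), so \eqref{eq:L} gives \(\Psi\cA\simeq\Psi\one\simeq\one\).
\end{proof}

Suppose that \(\pi\) is proper. Applying Case III to \(\pi_{\ast}F\), we obtain
\begin{equation}\label{eq:specialize}
\delta\bigl(\RG(W_{t},F)\bigr)=\delta\bigl(\RG(W_{0},\Psi F)\bigr)\qquad\text{for general }t.
\end{equation}

\section{Kummer twists on the projective line}

\begin{proposition}\label{prop:twist}
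Let \(U\subset\Gm\) be a dense open subset, let \(F\in\cD(U)\) be lisse and null, and let \(\cK\) be a Kummer system. Then
\[
\delta\bigl(\RG_{c}(U,F\otimes\cK)\bigr)=\delta\bigl(\RG_{c}(U,F)\bigr).
\]
\end{proposition}

We compare both sides with a twist that is ramified at a moving point. Let \(z\) be the coordinate on \(\Gm\). For \(t\in U\) put
\[
M_{t}=\RG_{c}\bigl(U\setminus\{t\},F\otimes\cK(z-t)\bigr).
\]
These are the stalks of a lisse object on \(U\), so \(\delta(M_{t})\) is independent of \(t\).

\begin{lemma}\label{lem:collision}
We have \(\delta(M_{t})=\delta(\RG_{c}(U,F\otimes\cK))\).
\end{lemma}
\begin{proof}
Let \(W\) be the blow-up of \(\PP^{1}_{z}\times\Aff^{1}_{t}\) at \((0,0)\), and let \(\pi=t\). Then \(W_{0}=C\cup B\), where \(C\) is the strict transform of \(\{t=0\}\) and \(B\) is the exceptional curve, with coordinate \(w=z/t\). The object \(G=F(z)\otimes\cK(z-t)\) is lisse and null on
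\[
\Omega=\{z\in U,\ t\neq0,\ z\neq t\}\subset W.
\]
The complement of \(\Omega\) is snc near \(W_{0}\). Its other components meet \(B\) at \(w=0,1,\infty\). By \eqref{eq:specialize}, \(\delta(M_{t})\) is the sum of the contributions of \(C\setminus B\) and of \(B\) to \(\delta(\RG(W_{0},\Psi G_{!}))\).

Near \(C\setminus B\), the formula for \(G\) makes sense at \(t=0\), and the resulting family of sheaves is topologically trivial in \(t\). Hence \(\Psi G_{!}\simeq(F\otimes\cK)_{!}\) there. This part contributes \(\delta(\RG_{c}(U,F\otimes\cK))\).

On \(B\), the object \(\Psi G_{!}\) is null by Lemma \ref{lem:snc}. On \(B\setminus\{0,1,\infty\}\) it is lisse, with the monodromy of \(F(tw)\otimes\cK(w-1)\) for a fixed small \(t\). The loop around \(w=1\) acts by a scalar. The monodromy is therefore abelian, and all composition factors have rank one. By Corollary \ref{cor:fermat}, the contribution of \(B\) is zero.
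\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:twist}]
Put \(z'=1/z\) and \(t'=1/t\). For fixed \(t\) we have
\[
\cK(z-t)\simeq\cK(z')^{\vee}\otimes\cK(z'-t').
\]
Apply Lemma \ref{lem:collision} in the coordinate \(z'\) to the null object \(F\otimes\cK(z')^{\vee}\). It gives \(\delta(M_{t})=\delta(\RG_{c}(U,F))\). Comparing with the same lemma in the coordinate \(z\) proves the proposition.
\end{proof}

\section{Coefficients with finite monodromy}

\begin{definition}
An object of \(\cD(X)\) is \emph{elementary} if, on the strata of some stratification, it is lisse and all composition factors of its cohomology sheaves have finite monodromy.
\end{definition}

\begin{theorem}\label{thm:finite}
If \(F\in\cD(X)\) is elementary, then \(\varepsilon(X,F)=0\).
\end{theorem}

We argue by induction on the dimension. For the rest of this section, fix \(n\geq1\) and assume the theorem in dimensions less than \(n\). Write \(\delta(Z)=\delta(\RG_{c}(Z,\one))\). Then \(\delta(Z)=0\) when \(\dim Z<n\). Consequently \(\delta\) is a birational invariant of varieties of pure dimension \(n\).

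\subsection{Additivity on smooth divisors}
Let \(S\) be a smooth connected projective variety of dimension \(n+1\). Two linearly equivalent smooth divisors on \(S\) have the same \(\delta\). This follows from Lemma \ref{lem:constant}, applied to the smooth members of the pencil that they span.

\begin{lemma}\label{lem:double}
Let \(D_{1}\), \(D_{2}\), \(D\) be smooth divisors on \(S\) whose sum is snc. If \(D\sim D_{1}+D_{2}\), then \(\delta(D)=\delta(D_{1})+\delta(D_{2})\).
\end{lemma}
\begin{proof}
Let \(s_{1}\), \(s_{2}\), \(s\) be their equations. Let \(W\) be the blow-up of
\[
\{s_{1}s_{2}=ts\}\subset S\times\Aff^{1}
\]
along the ideal \((s_{1},t)\). This ideal is invertible except where \(s_{1}=s_{2}=s=t=0\). Near that locus the two charts of the blow-up are
\[
t=s_{1}u,\quad s_{2}=us\qquad\text{and}\qquad s_{1}=tv,\quad s=vs_{2}.
\]
Thus \(W\) is smooth near \(W_{0}\), and \(W_{0}=D_{1}'\cup D_{2}'\) is a reduced snc divisor with \(D_{i}'\) birational to \(D_{i}\).

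Away from \(Z=D_{1}'\cap D_{2}'\) we have \(\Psi\one\simeq\one\). On \(Z\), the object \(\Psi\one\) is null by Lemma \ref{lem:snc}, and its cohomology sheaves are constant. Since \(\dim Z<n\), the induction hypothesis gives \(\delta(\RG(Z,\Psi\one))=0\). Now apply \eqref{eq:specialize}.
\end{proof}

\begin{corollary}\label{cor:pic}
There is a homomorphism \(\varphi\colon\Pic(S)\to\mathsf{A}\) such that \(\varphi(D)=\delta(D)\) for every smooth divisor \(D\).
\end{corollary}
\begin{proof}
Define \(\varphi\) on a very ample class by taking a smooth member. By Bertini's theorem and Lemma \ref{lem:double}, it is additive on the semigroup of very ample classes. It therefore extends to the group \(\Pic(S)\) that they generate.

Given a smooth divisor \(D_{1}\), choose \(H\) such that \(H\) and \(D_{1}+H\) are very ample. Take general members \(D_{2}\in|H|\) and \(D\in|D_{1}+H|\). Lemma \ref{lem:double} gives \(\delta(D_{1})=\varphi(D_{1}+H)-\varphi(H)\).
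\end{proof}

\subsection{Constant coefficients}

\begin{proposition}\label{prop:constant}
We have \(\delta(X)=0\) for every variety \(X\) of dimension \(n\).
\end{proposition}
\begin{proof}
By additivity and birational invariance, we may assume that \(X\) is an irreducible hypersurface of degree \(d\) in \(\PP^{n+1}\). By Hironaka's theorem there is a composition \(\mu\colon S\to\PP^{n+1}\) of blow-ups, in smooth centers of codimension at least two, such that
\[
\mu^{\ast}X=X'+\sum_{i}m_{i}E_{i}
\]
has snc support. Here \(X'\) is the strict transform of \(X\).

Each exceptional divisor \(E_{i}\) is birational to \(Z_{i}\times\PP^{a_{i}}\) with \(\dim Z_{i}<n\). So \(\delta(E_{i})=0\) by \eqref{eq:tensor}. The pullback \(H\) of a general hyperplane is smooth and birational to \(\PP^{n}\), so \(\delta(H)=0\). Since \(\mu^{\ast}X\sim dH\), Corollary \ref{cor:pic} yields
\[
\delta(X)=\delta(X')=d\,\delta(H)-\sum_{i}m_{i}\,\delta(E_{i})=0.\qedhere
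\]
\end{proof}

\subsection{Artin coefficients}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
We may assume that \(X\) is smooth and connected of dimension \(n\), and we may shrink it freely. By Lemma \ref{lem:devissage} it suffices to prove \(\delta(\RG_{c}(X,\cA))=0\) for Artin objects \(\cA\). By Brauer's induction theorem, \(\cA\) is an integral combination of direct images of Artin objects of rank one on finite \'etale covers of \(X\). Replacing \(X\) by these covers, we may assume that \(\cA\) has rank one.

By Kummer theory, after shrinking \(X\) we have \(\cA=\cK(f)\) for an invertible function \(f\). If \(f\) is constant, then \(\cA\simeq\one\) and Proposition \ref{prop:constant} applies. Otherwise, choose a dense open subset \(U\subset\Gm\) on which \(f_{!}\one\) is lisse, and replace \(X\) by \(f^{-1}(U)\). The fibres of \(f\) have dimension less than \(n\), so \(f_{!}\one\) is null. The projection formula and Propositions \ref{prop:twist} and \ref{prop:constant} give
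\[
\delta\bigl(\RG_{c}(X,\cA)\bigr)=\delta\bigl(\RG_{c}(U,f_{!}\one\otimes\cK)\bigr)=\delta\bigl(\RG_{c}(U,f_{!}\one)\bigr)=\delta(X)=0.\qedhere
\]
\end{proof}

\section{A determinant theorem for arbitrary coefficients}
We now remove the hypothesis on the monodromy.

\begin{theorem}\label{thm:main}
We have \(\varepsilon(X,F)=0\) for every variety \(X\) and every \(F\in\cD(X)\).
\end{theorem}

\subsection{Reduction to the multiplicative group}
By induction on \(\dim X\), we may assume that \(X\) is irreducible and carries a nonconstant function \(f\colon X\to\Gm\). The theorem holds on the fibres of \(f\). Fubini's theorem for Euler integrals then gives \(\varepsilon(X,F)=\varepsilon(\Gm,f_{!}F)\). It thus suffices to treat a nonzero motivic local system \(L\) on \(U=\Gm\setminus\Sigma\), where \(\Sigma\) is finite and nonempty.

Constant objects have defect zero. After adding the constant summand \((\det L_{x})^{\vee}\), we may therefore assume that \(L\) is null. By Proposition \ref{prop:twist} we may twist \(L\) by a Kummer system, and so arrange that its realization has no trivial quotient. Then \(\RG_{c}(U,L)\) is concentrated in degree one, with rank \(b=|\Sigma|\cdot\rk L\). What remains to be shown is
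\begin{equation}\label{eq:goal}
\delta\bigl(\HH^{1}_{c}(U,L)\bigr)=0.
\end{equation}

\subsection{The top exterior power}
Let \(Z\subset(\PP^{1})^{b}\times\Gm\) be the closure of the graph of the product map \(U^{b}\to\Gm\). Consider
\[
Z\xrightarrow{\ q\ }Y=Z/\mathfrak{S}_{b}\xrightarrow{\ \pi\ }\Gm .
\]
The map \(q\) is finite and \(\pi\) is projective. Since \(U^{b}\) is affine, \(((L[1])^{\boxtimes b})_{!}\) is perverse on \(Z\). Let \(G\) be the image of the antisymmetrizer on its direct image under \(q\), and put \(H=\pi_{\ast}G\). Then \(G\) is perverse, and the K\"unneth formula gives
\begin{equation}\label{eq:kunneth}
\RG_{c}(\Gm,H)\simeq\textstyle\bigwedge^{b}\HH^{1}_{c}(U,L),
\end{equation}
placed in degree zero.

The object \(G\) vanishes outside \(U^{b}/\mathfrak{S}_{b}\). Its stalk at a cycle \(\sum k_{i}[x_{i}]\), with the \(x_{i}\in U\) distinct, is a shift of \(\bigotimes_{i}\Sym^{k_{i}}L_{x_{i}}\). The determinant of a symmetric power of a motive is a power of its determinant. Hence \(G\) is null.

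\begin{lemma}\label{lem:support}
For every \(c\in\Gm\), the object \(\Phi_{c}G\) is supported on the finite set \(q(\Sigma^{b})\).
\end{lemma}
\begin{proof}
We may work on \(Z\). Let \((x_{1},\ldots,x_{b},c)\) be a point with \(x_{i}\notin\Sigma\) for some \(i\); the values \(x_{i}=0,\infty\) are allowed. The group \(\Gm\) acts on \(Z\) by scaling the \(i\)th and the last coordinates. Near our point, the local flow preserves the open set \(U^{b}\), and it covers a nowhere vanishing vector field on the base. So the pair consisting of \(Z\) and the sheaf is locally a product with a disc in the base. The vanishing cycles are therefore zero at this point.
\end{proof}

\begin{lemma}\label{lem:local}
We have \(\delta(\Phi_{c}H)=0\) for every \(c\in\Gm\).
\end{lemma}
\begin{proof}
By Lemma \ref{lem:support}, \(\Phi_{c}H\) is the sum of the stalks \((\Phi_{c}G)_{y}\) at the points \(y\in q(\Sigma^{b})\) over \(c\). At such a point \(G_{y}=0\), so this stalk is \((\Psi_{c}G)_{y}\).

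Stratify \(U^{b}/\mathfrak{S}_{b}\) by the multiplicities \(k_{i}\). The strata are smooth and connected, and \(\pi\) is nonconstant on each. Let \(T\) be a stratum with \(\pi^{-1}(c)\) removed, and put \(L'=G|_{T}\), which is lisse and null. By additivity it suffices to show that \(\delta((\Psi_{c}L'_{!})_{y})=0\).

Choose a projective resolution \(\mu\colon W\to\overline{T}\) of the closure of \(T\) in \(Y\), which is an isomorphism over \(T\) and for which \(D=W\setminus T\) is an snc divisor. Let \(N\) be the nearby cycles of \(L'_{!}\) computed on \(W\). Then
\[
(\Psi_{c}L'_{!})_{y}\simeq\RG\bigl(\mu^{-1}(y),N\bigr),
\]
and \(N\) is null by Lemma \ref{lem:snc}. By Theorem \ref{thm:finite}, it is enough to check that the restriction of \(N\) to \(\mu^{-1}(y)\) is elementary.

Near a point of \(\Sigma^{b}\), the set \(U^{b}\) is a product of punctured discs. There the monodromy of \(L^{\boxtimes b}\) is generated by commuting quasi-unipotent operators. Hence, over a small analytic neighborhood of \(y\), a subgroup of finite index in the monodromy group of \(L'\) acts unipotently. So over this neighborhood the realization of \(L'\) is, up to shift, an iterated extension of local systems with finite monodromy.

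The nearby cycles of such a local system vanish along the components of \(D\) outside the special fibre. At other points the Milnor fibre is homotopy equivalent to a finite union of tori. The cohomology of each torus is the space of invariants of the local system, tensored with an exterior algebra that is constant along the stratum of \(D\). These cohomology sheaves have finite monodromy, as required.
\end{proof}

\subsection{Hypergeometric sheaves}
We need the following classical fact, due to Levelt and Katz \cite[Chapters 3 and 5]{Kat}. Let \(P\) be an irreducible local system of rank \(r\) on \(\Gm\setminus\{1\}\), with quasi-unipotent local monodromies, whose monodromy at \(1\) is a pseudo-reflection. Then there is a rank one local system \(\cA\) of finite order on \((\Gm\setminus\{1\})^{r}\) such that
\begin{equation}\label{eq:hyp}
P\simeq\bigl(\sigma_{!}\cA[r-1]\bigr)\big|_{\Gm\setminus\{1\}},
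\end{equation}
where \(\sigma\) is the product map.

\begin{lemma}\label{lem:hyp}
We have \(\varepsilon(\Gm,H)=0\).
\end{lemma}
\begin{proof}
The object \(\Phi_{c}G[-1]\) is perverse with finite support, so \(\Phi_{c}H\) is concentrated in degree \(-1\). By \eqref{eq:kunneth},
\[
\sum_{c}\dim\HH^{-1}(\Phi_{c}H)=\chi_{c}(\Gm,H)=1.
\]
The functors \(\Phi_{c}[-1]\) are exact on perverse sheaves. Thus exactly one perverse composition factor of the realization of \(H\) has nonzero vanishing cycles, and these are one-dimensional and occur at a single point. After a translation we may assume that this point is \(1\). The other factors are irreducible local systems on \(\Gm\), hence Kummer systems.

The distinguished factor is either supported at \(1\), or is the intermediate extension of a local system \(P\) as above. In the second case, \eqref{eq:hyp} lifts \(P\) to a motivic local system. This lift has defect zero, by Theorem \ref{thm:finite} applied to \(\cA\) on the fibres of \(\sigma\) and on \(\sigma^{-1}(\Gm\setminus\{1\})\). Kummer systems have defect zero by the same theorem. Now apply Lemma \ref{lem:devissage} on \(\Gm\setminus\{1\}\).
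\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:snc}, \(\delta(\Psi_{c}H)\) equals the generic value of \(\delta(H_{t})\) for every \(c\). Since \(\chi_{c}(\Gm)=0\), equation \eqref{eq:kunneth} and Lemmas \ref{lem:hyp} and \ref{lem:local} give
\begin{align*}
\delta\bigl(\HH^{1}_{c}(U,L)\bigr)&=\delta\bigl(\RG_{c}(\Gm,H)\bigr)=\int_{\Gm}\delta(H_{t})\,d\chi\\
&=\sum_{c}\bigl(\delta(H_{c})-\delta(\Psi_{c}H)\bigr)=-\sum_{c}\delta(\Phi_{c}H)=0.
\end{align*}
This proves \eqref{eq:goal}.
\end{proof}

\section{Determinant classes and Weil classes}
A motive is \emph{of abelian type} if it lies in the Tannakian category generated by abelian varieties. Motives of Fermat type are of abelian type. A motive with rational coefficients is of abelian type if it becomes so after extending the coefficients, as one sees by restricting them again. By (N3) and Andr\'e's theorem \cite[Th\'eor\`eme 0.6.2]{And}, every Hodge class in a motive of abelian type is motivated.

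\subsection{The determinant class}

\begin{theorem}\label{thm:det}
The determinant class of every smooth connected projective complex variety is motivated.
\end{theorem}
\begin{proof}
Let \(X\) have dimension \(n\). Theorem \ref{thm:finite} gives \(\sum_{k}(-1)^{k}\delta(\HH^{k}(X))=0\). By Poincar\'e duality, \(\delta(\HH^{k}(X))+\delta(\HH^{2n-k}(X))=0\), so the terms with \(k\neq n\) cancel in pairs. Hence \(\det\HH^{n}(X)\) is of Fermat type, and the Hodge class that spans it is motivated.
\end{proof}

\begin{corollary}
Let \(X\) be a smooth connected projective surface with \(b_{1}(X)=0\). Suppose that the Hodge group of its transcendental cohomology \(T\) is \(\mathrm{SO}(T)\). Then every Hodge class on every power of \(X\) is motivated.
\end{corollary}
\begin{proof}
The motive of \(X\) is the sum of \(T\) and Tate motives. The motivic Galois group of \(T(1)\) contains \(\mathrm{SO}(T)\) and preserves the intersection form. By Theorem \ref{thm:det} it acts trivially on \(\det(T(1))\). It therefore equals \(\mathrm{SO}(T)\), and the two groups have the same tensor invariants.
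\end{proof}

\subsection{Weil classes}

\begin{theorem}\label{thm:weil}
Let \(g\) be an automorphism of finite order of a smooth connected projective variety \(X\) of dimension \(n\). Suppose that the eigenspace \(\HH^{k}(X)_{\zeta}\) is of abelian type for all \(k\neq n\) and all primitive \(m\)th roots of unity \(\zeta\). Then the motive \(\bigwedge_{K}^{r}V\) of the introduction is of abelian type, and its Hodge classes are motivated. The hypothesis holds when \(n=2\).
\end{theorem}
\begin{proof}
Let \(h\colon X\to X/\langle g\rangle\) be the quotient map. The \(\zeta\)-eigensheaf of \(h_{\ast}\one\) is elementary and null, and its cohomology is \(\HH^{\bullet}(X)_{\zeta}\). By Theorem \ref{thm:finite}, the alternating product of the motives \(\det\HH^{k}(X)_{\zeta}\) is of Fermat type. So \(\det\HH^{n}(X)_{\zeta}\) is of abelian type. We conclude from
\[
\Bigl(\textstyle\bigwedge_{K}^{r}V\Bigr)\otimes\Qb\simeq\displaystyle\bigoplus_{\zeta}\det\HH^{n}(X)_{\zeta}.
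\]
For a surface, \(\HH^{1}(X)\) and \(\HH^{3}(X)\) come from the Albanese variety, and \(\HH^{0}(X)\) and \(\HH^{4}(X)\) are Tate motives.
\end{proof}

Theorem \ref{thm:main} also applies to pieces of cohomology that are not cut out by automorphisms.

\begin{corollary}
Let \(L\) be a motivic local system on a smooth connected affine curve \(C\), whose realization has no trivial quotient. If \(\det L_{x}\) is of abelian type for one point \(x\), then so is \(\det\HH^{1}_{c}(C,L)\).
\end{corollary}
\begin{proof}
Only \(\HH^{1}_{c}\) can be nonzero, so \(\delta(\HH^{1}_{c}(C,L))=-\chi_{c}(C)\,\delta(L_{x})\).
\end{proof}

The hypothesis on \(\det L_{x}\) holds for every motivic subquotient of the relative cohomology of an abelian scheme over \(C\).

\begin{remark}\label{rmk:limits}
Theorem \ref{thm:main} controls an alternating product of determinants. In the proof of Theorem \ref{thm:det}, the degrees \(k\) and \(2n-k\) cancel, so the argument says nothing about either one separately. The first case that we leave open is whether the Hodge class spanning \(\det\HH^{2}(X)\) is motivated for every smooth projective threefold \(X\).
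\end{remark}

\begin{thebibliography}{99}

\bibitem{And} Y.~Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES \textbf{83} (1996).

\bibitem{Ara} D.~Arapura, \emph{An abelian category of motivic sheaves}, Adv. Math. \textbf{233} (2013).

\bibitem{Ayo} J.~Ayoub, \emph{Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique, II}, Ast\'erisque \textbf{315} (2007).

\bibitem{Bei} A.~Beilinson, \emph{How to glue perverse sheaves}, in \(K\)-theory, arithmetic and geometry, Lecture Notes in Math. \textbf{1289}, Springer, 1987.

\bibitem{DelH} P.~Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES \textbf{40} (1971).

\bibitem{DelL} P.~Deligne, \emph{Valeurs de fonctions \(L\) et p\'eriodes d'int\'egrales}, Proc. Sympos. Pure Math. \textbf{33}, Part 2, Amer. Math. Soc., 1979.

\bibitem{Fre} J.~Fres\'an, \emph{Periods of Hodge structures and special values of the gamma function}, Invent. Math. \textbf{208} (2017).

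\bibitem{GL} O.~Gabber and F.~Loeser, \emph{Faisceaux pervers \(\ell\)-adiques sur un tore}, Duke Math. J. \textbf{83} (1996).

\bibitem{HMS} A.~Huber and S.~M\"uller-Stach, \emph{Periods and Nori motives}, Springer, 2017.

\bibitem{IM} F.~Ivorra and S.~Morel, \emph{The four operations on perverse motives}, J. Eur. Math. Soc. \textbf{26} (2024).

\bibitem{Kat} N.~M.~Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. \textbf{124}, Princeton Univ. Press, 1990.

\bibitem{Lau} G.~Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES \textbf{65} (1987).

\bibitem{LM} M.~Levine and F.~Morel, \emph{Algebraic cobordism}, Springer, 2007.

\bibitem{LP} M.~Levine and R.~Pandharipande, \emph{Algebraic cobordism revisited}, Invent. Math. \textbf{176} (2009).

\bibitem{LS} F.~Loeser and C.~Sabbah, \emph{\'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes}, Comment. Math. Helv. \textbf{66} (1991).

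\bibitem{OAI} OpenAI, \emph{The rational Hodge conjecture for products of K3 surfaces}, preprint, October 2026, github.com/openai/math.

\bibitem{Sai} T.~Saito, \emph{Jacobi sum Hecke characters, de Rham discriminant, and the determinant of \(\ell\)-adic cohomologies}, J. Algebraic Geom. \textbf{3} (1994).

\bibitem{ST} T.~Saito and T.~Terasoma, \emph{Determinant of period integrals}, J. Amer. Math. Soc. \textbf{10} (1997).

\bibitem{Sch} C.~Schoen, \emph{Hodge classes on self-products of a variety with an automorphism}, Compositio Math. \textbf{65} (1988).

\bibitem{Tera} T.~Terasoma, \emph{A product formula for period integrals}, Math. Ann. \textbf{298} (1994).

\bibitem{Tere} L.~Terenzi, \emph{Tensor structure on perverse Nori motives}, preprint, 2024.

\bibitem{Tub} S.~Tubach, \emph{On the Nori and Hodge realisations of Voevodsky motives}, Compos. Math. (2025).

\bibitem{Voi} C.~Voisin, \emph{The Hodge conjecture}, in Open problems in mathematics, Springer, 2016.

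\end{thebibliography}

\end{document}
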